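\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\An}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\lx}{\langle}
\newcommand{\rx}{\rangle}

\begin{document}

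\title[Felder's $R$-matrix and corner transfer matrices]
{Felder's elliptic $R$-matrix and corner transfer matrices in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Baxter's corner transfer matrix method gives the correct thermodynamic limit for a class of solvable lattice models that need not have crossing symmetry. The class contains the Jimbo--Miwa--Okado models, defined by Felder's elliptic $R$-matrix on the root system $A_{n-1}$, for every rank and level and throughout regimes II and III. We obtain the free energy, a spectral gap, the local height probabilities and the vertex operator formula for correlation functions.
\end{abstract}

\maketitle

\section{Introduction}

Baxter introduced the eight-vertex solid-on-solid model in order to diagonalize the transfer matrix of the eight-vertex model \cite{b1}. Its Boltzmann weights, and their extension to the root system $A_{n-1}$ by Jimbo, Miwa and Okado \cite{jmo1}, are the entries of the dynamical $R$-matrix defining Felder's elliptic quantum group \cite{f}. On a finite lattice, the link between the algebra and the model is well understood. Rosengren \cite{r} identified partition functions with values of a cobraiding, and the inversion relation with its unitarity. In rank one, he derived crossing symmetry from the antipode and expressed special partition functions as elliptic hypergeometric series. Our aim is to pass from such local identities to the infinite lattice, in any rank.

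The expected answer dates from the 1980s. The free energy is predicted by the \emph{inversion relation method} \cite{s,b2}, and the order parameters by the \emph{corner transfer matrix method} \cite{b2}. According to the latter, the probability of finding the height $a$ at a given site, in the phase attached to a ground state $\ga$, is
\begin{equation}\label{lhp}
P_\ga(a)=\frac{G_a\,X_{\ga,a}(x^2)}{\sum_b G_b\,X_{\ga,b}(x^2)}.
\end{equation}
Here, $x$ measures the temperature, $G_a$ is an explicit product, and $X_{\ga,a}$ is a generating function for one-dimensional paths from $a$ that end up in $\ga$. Andrews, Baxter and Forrester \cite{abf} evaluated these sums for $n=2$. For general $n$, Jimbo, Miwa and Okado \cite{jmo1,jmo2} found them to be branching functions of the affine Lie algebra $A_{n-1}^{(1)}$. The method was later extended to all correlation functions by means of vertex operators \cite{fjmmn,jm}.

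The evaluation of $X_{\ga,a}$ is a theorem, but the derivation of \eqref{lhp} is heuristic. It assumes that the partition function of a quadrant converges to an operator $\ze^K$, where $\ze$ is the spectral parameter, and that the spectrum of $K$ may be read off at zero temperature. The inversion relation method likewise assumes that the free energy is analytic in a suitable domain. Rigorous results are available for the Ising and six-vertex models; for the latter, see \cite{dk} on the free energy and the recent paper \cite{fk} on order parameters. These models have rank one. For $n\geq 3$, we know of no proof of either prediction.

In the present paper, we prove both predictions from four local conditions on the weights: the Yang--Baxter equation, two inversion relations and a diagonal limit at zero temperature. We show that they hold for the $A_{n-1}$ models of any level, at all temperatures below the critical one, in each of the regimes II and III. We work on a torus, and the phases are the pure components of the limit state. Fixed boundary conditions and the critical point are not treated.

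The main obstacle in higher rank is that the vector representation is not self-dual. A face turned through a right angle then belongs to a different model, so there is no crossing symmetry relating the two boundary circles of the physical annulus of spectral parameters. Our proof treats the two circles differently. On the outer one, the faces are unitary. We show that the transfer matrix is then unitary up to an exponentially small error in operator norm. Its eigenvalues thus have winding numbers, and these cannot change with the temperature. This constructs the phases. On the inner circle, the second inversion relation produces a quantum channel that commutes with translation. Comparing its fixed points with those of translation identifies the density matrix of a half-line.

Several ingredients have a history. The relation between corner transfer matrices and the boost operator is due to Tetel'man and Thacker \cite{te,th}, and the relation to density matrices is discussed in \cite{pkl}. Inversion identities with small corrections are used in \cite{ksz} to compute excitations, and in \cite{imp} to construct quasi-local charges. The endomorphisms in Lemma \ref{bl} are of the type studied in \cite{cl}, and the submultiplicativity in Lemma \ref{fl} is familiar for forgetful quantum channels \cite{kw}. The transport in \S\ref{ws} is a version of quasi-adiabatic continuation \cite{hw,bmns}.

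The paper is arranged as follows. In \S\ref{ms}, we describe the class of models and state the main results, Theorems \ref{tt}, \ref{ct} and \ref{vt}. In \S\ref{fs}, we apply them to Felder's $R$-matrix. In \S\ref{bs}, we construct the boost and deduce the key locality estimate. The phases are built in \S\ref{ws}, and in \S\ref{es} we prove that they dominate the partition function. In \S\ref{cs}, we obtain the corner transfer matrix and the vertex operators. An Appendix collects the consequences of Lieb--Robinson bounds that we use.

\section{Face models}\label{ms}

\subsection{Paths and observables}

Fix a finite directed graph in which each vertex has incoming and outgoing edges. Loops and multiple edges are allowed. The vertices are called \emph{heights}, and an edge $e$ goes from $s(e)$ to $t(e)$. A \emph{path} is a sequence of edges $e_j:a_{j-1}\to a_j$. Let $\PP_m$ be the Hilbert space with the paths $(e_1,\dots,e_m)$ as orthonormal basis, and $\CC_m$ the span of the closed paths.

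For a finite interval $I\subseteq\Z$, let $\A_I$ be the algebra of operators on the span of the paths $(e_j)_{j\in I}$ that preserve the first and last height. These operators act on longer paths, and the algebras of disjoint intervals commute. They generate a $C^*$-algebra $\A$, with a shift $\si$ taking $\A_I$ to $\A_{I+1}$. We write $\A_+$ for the subalgebra generated by the intervals in $[1,\infty)$.

We also need operators that move the end of a half-line. Let $\B_m$ be the algebra of operators on $\PP_m$ that preserve $a_m$, and $\B$ the completion of $\bigcup_m\B_m$. Then, $\A_+$ consists of the elements of $\B$ that preserve $a_0$.

Elements of $\A_I$ or $\B_m$ are called \emph{local}. We call $X\in\A$ \emph{localized} if its distance to $\A_{[-r,r]}$ is $O(e^{-cr})$. Throughout, $C$ and $c$ are positive constants that may change from line to line but do not depend on the size of the system.

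\subsection{Boltzmann weights}

Let $R(\ze)$ be an operator on $\PP_2$ preserving $a_0$ and $a_2$, and depending on a parameter $x\in[0,x_1]$, where $0<x_1<1$. Its entry $R^{e'f'}_{ef}=\lx e'f'|R|ef\rx$ is the weight of the face bounded by the two paths. We write $R_j$ for $R$ acting on $(e_j,e_{j+1})$, and $\An=\{x\leq|\ze|\leq1\}$. Our assumptions are as follows.

\begin{enumerate}
\item[(A1)] $R$ is holomorphic in $(\ze,x)$ near $\{|\ze|=1\}\times[0,x_1]$ and, for fixed $x>0$, in $\ze$ near $\An$. Moreover, $R(1)=1$ and
\begin{equation}\label{yb}
R_1(\ze)R_2(\ze\ze')R_1(\ze')=R_2(\ze')R_1(\ze\ze')R_2(\ze).
\end{equation}
\item[(A2)] For $|\ze|=1$, $R(\ze)^*=R(1/\ze)=R(\ze)^{-1}$.
\item[(A3)] There are positive continuous functions $G_a$ of $x\in[0,x_1]$ such that, for $|\ze|=x>0$ and any heights $b,b'$, the \emph{rotated matrix}
$$\left(\frac{G_aG_c}{G_bG_{b'}}\right)^{1/2}R^{e'f'}_{ef}(\ze)$$
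is unitary. Its rows are labelled by the pairs $e:a\to b$, $e':a\to b'$ and its columns by the pairs $f:b\to c$, $f':b'\to c$, with $a$ and $c$ arbitrary.
\item[(A4)] At $x=0$, $R(\ze)$ is diagonal with entries $\ze^{H(e,f)}$, where $H\geq0$. The set $\Gamma$ of two-sided infinite paths with $H(e_j,e_{j+1})=0$ for all $j$ is finite and non-empty.
\end{enumerate}

Conditions (A2) and (A3) are the first and second inversion relations. They fix the scalar normalization of $R$. Note that $R(\ze)^*=R(\bar\ze)$ on $\An$.

The elements of $\Gamma$ are called \emph{ground states}. They have a common period $\varpi$, and the side lengths $M$ and $N$ of the torus will always be multiples of $\varpi$. We write $\ga'$ for the shifted ground state, $\ga'_j=\ga_{j+1}$. A long path must repeat an edge near each end. Hence, there is a number $r_0$ such that
\begin{equation}\label{gs}
\text{a path with $H\equiv0$ follows a ground state, except for $r_0$ edges at each end.}
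\end{equation}

\subsection{Transfer matrices}

Let $S_N=R_N\dotsm R_2R_1$, acting on $\PP_{N+1}$. Define its blocks $S_{fe}$ on $\PP_N$ and the transfer matrix $T$ on $\CC_N$ by
$$\lx\mathbf e'|S_{fe}|\mathbf e\rx=\lx\mathbf e'f|S_N|e\,\mathbf e\rx,\qquad T(\ze)=\sum_eS_{ee}(\ze).$$
Thus, $T$ is a cyclic row of $N$ faces, $T(1)$ is the cyclic shift, and $\Tr T(\ze)^M$ is the partition function of the torus.

\begin{lemma}\label{el}
Let $x>0$. Then, $\|S_N(\ze)\|$ and $\|T(\ze)\|$ are bounded on $\An$, uniformly in $N$. The operators $T(\ze)$ and their adjoints all commute.
\end{lemma}

\begin{proof}
For $|\ze|=1$, $S_N$ is unitary. For $|\ze|=x$, the product of $N$ rotated matrices is a unitary map from the span of the pairs $(\mathbf e,f)$ to that of the pairs $(e,\mathbf e')$. The factors $G$ telescope, so its blocks are bounded multiples of $S_{fe}$, and conversely. The first claim follows from the maximum principle.

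It is enough to prove the second claim for generic $\ze,\ze'$ on the unit circle. With $S^+=R_{N+1}\dotsm R_2$, \eqref{yb} gives
$$R_{N+1}(\ze/\ze')S_N(\ze)S^+(\ze')=S_N(\ze')S^+(\ze)R_1(\ze/\ze'),$$
and $[T(\ze),T(\ze')]=0$ follows as usual. The same identity can be written
$$S_N(\ze')^*R_{N+1}(\ze/\ze')S_N(\ze)=S^+(\ze)R_1(\ze/\ze')S^+(\ze')^*,$$
that is,
$$\sum_{g,g'}S_{g'e'}(\ze')^*S_{ge}(\ze)\,R^{g'f'}_{gf}=\sum_{g,g'}R^{e'g'}_{eg}\,S_{f'g'}(\ze)S_{fg}(\ze')^*.$$
So the matrix $R^{e'f'}_{ef}(\ze/\ze')$, with rows $(e,e')$ and columns $(f,f')$, intertwines two operator-valued matrices with traces $T(\ze')^*T(\ze)$ and $T(\ze)T(\ze')^*$. By (A3) and analyticity, it is generically invertible.
\end{proof}

\subsection{Main results}

Our first result describes the thermodynamic limit.

\begin{theorem}\label{tt}
Assume \emph{(A1)--(A4)}. There are pure, mutually inequivalent states $\om_\ga$ on $\A$, $\ga\in\Gamma$, with exponentially decaying correlations and $\om_\ga\circ\si=\om_{\ga'}$. For local $X$, $\om_\ga(X)$ is real-analytic in $x\in[0,x_1]$ and equals $\lx\ga|X|\ga\rx$ at $x=0$. For fixed $0<x<|\ze|<1$, the following holds.

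\emph{(a)} For large $N$, exactly $|\Gamma|$ eigenvalues of $T(\ze)$ lie within $O(e^{-cN})$ of $\varpi$-th roots of unity. All the others have modulus at most $e^{-c}$.

\emph{(b)} If $M,N\to\infty$ with $\log N=o(M)$ and $\log M=o(N)$, then
$$\Tr\big(X\,T(\ze)^M\big)\to\sum_{\ga\in\Gamma}\om_\ga(X)$$
for each local $X$. In particular, $\Tr T(\ze)^M\to|\Gamma|$.
\end{theorem}

Since the $\om_\ga$ are pure and inequivalent, they are determined by their sum. If the weights are non-negative, (b) says that the distribution of a row converges to the average of $|\Gamma|$ probability measures, each mixing under $\si^\varpi$. We write $P_\ga$ for these measures, and $P_\ga(a)$ for the probability that $a_0=a$.

Let $\Omega_\ga$ be the set of paths $\mathbf e=(e_1,e_2,\dots)$ that eventually agree with $\ga$, and let $\HH_\ga=\ell^2(\Omega_\ga)$. We write $G$ for multiplication by $G_{a_0}$, and
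$$E(\mathbf e)=\sum_{j\geq1}jH(e_j,e_{j+1}),\qquad X_{\ga,a}(y)=\sum_{\mathbf e\in\Omega_\ga,\ a_0=a}y^{E(\mathbf e)}.$$
Let $h_j=R_j'(1)$. We will see in Lemma \ref{bl} that the formal sum $\sum_{j\geq1}jh_j$ generates a group $\al_t$ of automorphisms of $\B$, the \emph{boost}. It acts as conjugation by an infinite quadrant of faces $R(e^{it})$. Thus, the operator $\ze^K$ in the next theorem is the corner transfer matrix.

\begin{theorem}\label{ct}
For $x>0$ and $\ga\in\Gamma$, there are an irreducible representation $\pi_\ga$ of $\B$ on $\HH_\ga$ and a self-adjoint operator $K=K_\ga$, commuting with $a_0$, such that $e^{itK}$ implements $\al_t$ and
\begin{equation}\label{cf}
\om_\ga(X)=\frac1{Z_\ga}\Tr\big(Gx^{2K}\pi_\ga(X)\big),\qquad X\in\A_+,
\end{equation}
where $Z_\ga=\Tr(Gx^{2K})<\infty$. The joint spectrum of $(a_0,K)$ is that of $(a_0,E)$, with the same multiplicities. In particular, \eqref{lhp} holds.
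\end{theorem}

\begin{theorem}\label{vt}
There are operators $\Phi_e:\HH_\ga\to\HH_{\ga'}$, taking the height $s(e)$ to $t(e)$, such that $\Phi_e(\ze)=\ze^{-K}\Phi_e\ze^K$ is bounded for $\ze\in\An$, and
\begin{gather*}
\sum_e\Phi_e^*\Phi_e=1,\qquad \Phi_e\Phi_f^*=\delta_{ef}1_{a_0=t(e)},\qquad \sum_eG_{s(e)}\Phi_e(x)\Phi_e(x)^*=G,\\
\Phi_f(\ze_2)\Phi_e(\ze_1)=\sum_{e',f'}R^{ef}_{e'f'}(\ze_1/\ze_2)\,\Phi_{f'}(\ze_1)\Phi_{e'}(\ze_2),\qquad|\ze_1|=|\ze_2|=1.
\end{gather*}
For paths $\mathbf e,\mathbf f$ of length $m$ with the same end heights,
$$\om_\ga\big(|\mathbf e\rx\lx\mathbf f|\big)=\frac1{Z_\ga}\Tr\big(Gx^{2K}\Phi_{e_1}^*\dotsm\Phi_{e_m}^*\Phi_{f_m}\dotsm\Phi_{f_1}\big).$$
\end{theorem}

Relations of this kind are postulated in \cite{fjmmn,jm}, where they lead to difference equations of $q$-Knizhnik--Zamolodchikov type for the correlation functions.

\section{Felder's elliptic $R$-matrix}\label{fs}

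\subsection{The restricted models}

Fix $n\geq 2$ and a level $\ell\geq2$. For $0\leq x<1$, let
$$q=x^2,\qquad p=q^{n+\ell},\qquad\theta(z)=\prod_{j\geq0}(1-p^jz)(1-p^{j+1}/z).$$
The heights are the vectors $\la\in\Z^n/\Z(1,\dots,1)$ with
$$\la_1>\dots>\la_n>\la_1-n-\ell.$$
They are the dominant weights of $A_{n-1}^{(1)}$ of level $\ell$, shifted by the Weyl vector. The edges are the steps $\la\to\la+\ep_\mu$ between heights, with $\ep_\mu$ a unit vector. Put
$$G_\la=\prod_{\mu<\nu}\theta(q^{\la_\mu-\la_\nu}).$$

Write $|\mu\nu\rx$ for the path $\la\to\la+\ep_\mu\to\la+\ep_\mu+\ep_\nu$, and let $d=\la_\mu-\la_\nu-\delta_{\mu\nu}$. We treat the two regimes together by setting
$$(m,D,k)=\begin{cases}(n,\ d,\ \nu-\mu)&\text{in regime III},\\(\ell,\ -d,\ \nu-\mu-d)&\text{in regime II}.\end{cases}$$
The unnormalized weights are
\begin{equation}\label{fw}
\widetilde R(\ze)|\mu\nu\rx=\ze^{k-1}\frac{\theta(q^D\ze^m)}{\theta(q^D)}\,|\mu\nu\rx+\frac{x\,\theta(\ze^m)}{\ze\,\theta(q)}\,s_d\,|\nu\mu\rx,
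\end{equation}
where $s_d\geq0$ and $s_d^2=\theta(q^{d+1})\theta(q^{d-1})/\theta(q^d)^2$. The factor $s_d$ vanishes if $\mu=\nu$ or if $|\nu\mu\rx$ is not a path. The weights are non-negative for $q^{1/m}<\ze<1$. Finally, let $R=\widetilde R/\kappa$, where
\begin{gather}\label{ka}
\kappa(\ze)=\frac1{\theta(q)}\exp\left(-\sum_{j\geq1}\frac{A_j\ze^{mj}+B_j\ze^{-mj}}{j(1-p^j)(1-q^{mj})}\right),\\
\notag A_j=q^j-q^{mj}+(p/q)^j-p^j,\qquad B_j=q^{mj}-q^{(m+1)j}+p^j-p^jq^{(m-1)j}.
\end{gather}
The series converges for $q^m<|\ze|^m<1/q$.

\begin{proposition}\label{fp}
In both regimes, $R$ satisfies \emph{(A1)--(A4)} for each $x_1<1$.
\end{proposition}

\begin{proof}
Written in the conjugate modulus, and up to scalar and gauge factors, the weights of \cite{jmo1} are
$$R^0(z)|\mu\nu\rx=\frac{\theta(q^dz)}{\theta(q^d)}\,|\mu\nu\rx\pm\frac{x\,\theta(z)}{\theta(q)}\,s_d\,|\nu\mu\rx.$$
On the restricted paths, they satisfy the Yang--Baxter equation and
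$$R^0(z)R^0(1/z)=\theta(qz)\theta(q/z)/\theta(q)^2.$$
This holds for either sign, and it remains true if the first term is multiplied by a gauge factor $z^{c_1d+c_2(\nu-\mu)}$. Up to a power of $\ze$, \eqref{fw} is of this form, with $z=\ze^n$ in regime III and $z=\ze^{-\ell}$ in regime II.

Using $\log\theta(z)=-\sum_{j\geq1}(z^j+p^jz^{-j})/j(1-p^j)$, one finds that
\begin{equation}\label{km}
\theta(q)|\kappa(\ze)|=\begin{cases}|\theta(q\ze^m)|,&|\ze|=1,\\|\theta(\ze^m)|,&|\ze|=x.\end{cases}
\end{equation}
Since $R$ is real symmetric for real $\ze$, (A1) and (A2) follow.

We turn to (A3). If $b\neq b'$, the rotated matrix is empty unless $b-b'=\ep_\mu-\ep_\nu$. In that case, put $a=b-\ep_\mu$ and $c=b+\ep_\nu$. Then, $G_bG_{b'}=s_d^2G_aG_c$, so $a$ and $c$ are heights. The matrix has the single entry $x\theta(\ze^m)/\ze\theta(q)\kappa(\ze)$, which has modulus one by \eqref{km}.

If $b=b'$, the rows are the indices $\mu$ with $b-\ep_\mu$ a height, and the columns are the indices $\nu$ with $b+\ep_\nu$ a height. These are equal in number. With $y_j=q^{b_j}$, we have
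$$g_\nu^\pm=\frac{G_{b\pm\ep_\nu}}{G_b}=q^{\pm(1-\nu)}\prod_{j\neq\nu}\frac{\theta(q^{\pm1}y_\nu/y_j)}{\theta(y_\nu/y_j)},$$
which vanishes unless $b\pm\ep_\nu$ is a height. The rotated entries of $\widetilde R$ are
$$\ze^{e_{\mu\nu}}\big(g_\mu^-g_\nu^+\big)^{1/2}\,\frac{\theta(zy_\mu/qy_\nu)}{\theta(y_\mu/qy_\nu)},$$
where $e_{\mu\nu}=\nu-\mu-1$ in regime III and $e_{\mu\nu}=\ell+\nu+b_\nu-\mu-b_\mu$ in regime II. Let $\iota=0$ and $\iota=1$, respectively, so that $z\bar z=q^np^{-\iota}$ for $|\ze|=x$. Then,
$$w^\iota\,\frac{\theta(zy_\mu/qw)\,\theta(\bar zy_{\mu'}/qw)}{\theta(y_\mu/qw)\,\theta(y_{\mu'}/qw)}\prod_{j=1}^n\frac{\theta(qw/y_j)}{\theta(w/y_j)}\,\frac{dw}w$$
is invariant under $w\mapsto pw$. Its poles are at $w=y_\nu$ and, if $\mu=\mu'$, at $w=y_\mu/q$. The residue theorem gives
$$\sum_\nu y_\nu^\iota q^\nu g_\nu^+\,\frac{\theta(zy_\mu/qy_\nu)\,\theta(\bar zy_{\mu'}/qy_\nu)}{\theta(y_\mu/qy_\nu)\,\theta(y_{\mu'}/qy_\nu)}=\delta_{\mu\mu'}\Big(\frac{y_\mu}q\Big)^\iota\frac{q^{\mu+1}|\theta(z)|^2}{g_\mu^-\,\theta(q)^2}.$$
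So the rows are orthogonal of length $|\theta(\ze^m)|/\theta(q)$, and (A3) follows from \eqref{km}.

At $x=0$ we have $\kappa=1$, and $R$ is diagonal with $H=k-1$ for $D>0$ and $H=k-1+m$ for $D<0$. In regime III, $H$ is the residue of $\nu-\mu-1$ in $\{0,\dots,n-1\}$. The ground states are the paths through the weights
\begin{equation}\label{g3}
\xi+\Lambda_{i+j},\qquad j\in\Z,
\end{equation}
where $\xi$ is dominant of level $\ell-1$ and $\Lambda_i$, $i\in\Z/n\Z$, is a fundamental weight. In regime II, view the $\la_j$ as particles on $\Z/(n+\ell)\Z$. Then, $H$ counts the empty sites passed in going forward from particle $\mu$, after its move, to particle $\nu$. So each edge has exactly one successor with $H=0$, namely the move of the front particle of the same cluster. Hence, $\Gamma$ is finite and non-empty in both cases.
\end{proof}

\subsection{Free energy and height probabilities}

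Theorems \ref{tt}--\ref{vt} now apply. In particular, we have the following result.

\begin{corollary}
For all $n,\ell\geq2$ and $0<x<\ze<1$, in both regimes, the torus partition function of the weights \eqref{fw} is
$$|\Gamma|\,\kappa(\ze)^{MN}(1+o(1))$$
in the limit of \emph{Theorem \ref{tt}(b)}. The transfer matrix has a gap below its $|\Gamma|$ leading eigenvalues, and the height probabilities are given by \eqref{lhp}.
\end{corollary}

In regime III, $|\Gamma|=n\binom{n+\ell-2}{n-1}$, and the probabilities can be expressed through integrable highest weight modules $V(\cdot)$. Let $\ga$ be the ground state \eqref{g3}. By \cite{jmo2,jmmo}, $X_{\ga,\la}(q)$ is the generating function for the copies of $V(\la)$ in $V(\xi)\ot V(\Lambda_i)$, counted by the principal degree of their highest weight vectors. (These papers use the homogeneous degree; summation by parts converts it to $E$.) Moreover, the principally graded dimension $\dim_qV(\la)$ is $G_\la$ times a factor depending only on $n$, $\ell$ and $q$ \cite[Prop.\ 10.10]{k}. This gives the formula proposed by Jimbo, Miwa and Okado.

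\begin{corollary}
In regime \emph{III}, for all $0<q<1$,
$$P_\ga(\la)=\frac{\dim_q\big(V(\xi)\ot V(\Lambda_i)\big)[\la]}{\dim_qV(\xi)\,\dim_qV(\Lambda_i)},$$
where $[\la]$ denotes the isotypic component labelled by the height $\la$.
\end{corollary}

If $\ell\to\infty$ and $\la$ moves away from all walls of the alcove, \eqref{fw} tends to the weights of the antiferromagnetic $U_q(\widehat{\mathfrak{sl}}_n)$ vertex model. The graph then has one height and $n$ loops. Conditions (A1)--(A4) persist, so the theorems apply to that model as well.

\section{The boost}\label{bs}

We return to a general $R$ satisfying (A1)--(A4). In this Section, $R_j$ is evaluated at $\ze=e^{it}$, a dot means $d/dt$, and all estimates are uniform in $x\in[0,x_1]$. Besides $S_L=R_L\dotsm R_1$, we use
$$\check S_L(\ze)=R_1(\ze)\dotsm R_L(\ze)=S_L(\bar\ze)^*.$$

\begin{lemma}\label{bl}
For $k\geq0$ and $X\in\B$, the norm limit
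$$\al_t^{(k)}(X)=\lim_{L\to\infty}\Ad\exp\Big(it\sum_{j=1}^Ljh_{k+j}\Big)(X)$$
exists and is continuous in $(t,x)$. It defines a group of automorphisms with period $2\pi$, and
\begin{equation}\label{bf}
\al_t^{(k)}\al_{-t}^{(k+1)}(X)=\lim_{L\to\infty}\Ad(R_L\dotsm R_{k+1})(X),
\end{equation}
uniformly in $(t,x)$.
\end{lemma}

We write $\al_t=\al_t^{(0)}$. Since $\al^{(m)}_t$ fixes $\B_m$, $\al_t$ acts on $\B_m$ as the product of the maps \eqref{bf} for $0\leq k<m$. This is the quadrant of faces mentioned in \S\ref{ms}.

\begin{proof}
It is enough to take $k=0$. Let $K_L=\sum_{j\leq L}jh_j$, $K_L'=\sum_{j\leq L}jh_{j+1}$ and $X\in\B_m$, $m\geq 1$. Let $c_j(s)$ be the supremum of $\|[\Ad(e^{is'K_L})X,Y]\|$ over all $L$, $|s'|\leq s$ and $Y$ of norm one supported in $[j+1,\infty)$. Only the term $jh_j$ couples that half-line to its complement. Passing to the interaction picture for this term gives
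$$c_j(s)\leq2j\|h\|\int_0^sc_{j-1}(s')\,ds',\qquad j\geq m,$$
and hence
\begin{equation}\label{lr}
c_j(s)\leq2\|X\|\binom j{m-1}\big(2\|h\|s\big)^{j-m+1}.
\end{equation}
For $s\leq s_0=1/(1+4\max_x\|h\|)$, this decays exponentially in $j$. Replacing $L$ by $L+1$ changes $\Ad(e^{itK_L})X$ by at most $(L+1)\|h\||t|c_L(|t|)$. So the limit exists for $|t|\leq s_0$, uniformly in $(t,x)$. As $s_0$ is independent of $X$ and the maps are isometric, this extends to all $X\in\B$, and then to all $t$ by the group law.

Differentiating \eqref{yb} at $\ze'=1$ gives
$$\dot R_jR_{j+1}-R_j\dot R_{j+1}=iR_jR_{j+1}h_j-ih_{j+1}R_jR_{j+1}.$$
Insert this in $\check S=\check S_{L+1}$, multiply by $j$ and sum over $j\leq L$. The result is
$$\frac{d\check S}{dt}=i\check SK_L-iK_L'\check S+(L+1)\check SR_{L+1}^{-1}\dot R_{L+1}.$$
Thus, the derivative in $s$ of $\Ad\big(e^{isK_L'}\check S(e^{i(t+s)})e^{-isK_L}\big)X$ has norm at most $C(L+1)c_L(|s|)$, which tends to zero for $|s|\leq s_0$.

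For local $X$, $\Ad(\check S_L)X$ is eventually constant in $L$, so it defines an endomorphism $\psi_t$ of $\B$. We have shown that $\al^{(1)}_s\psi_{t+s}\al_{-s}=\psi_t$ for $|s|\leq s_0$. Since $\psi_0$ is the identity,
\begin{equation}\label{ps}
\lim_{L\to\infty}\Ad(\check S_L)=\psi_t=\al^{(1)}_{-t}\al_t
\end{equation}
for all $t$. In particular, $\psi_t$ is onto. With $Y=\psi_{-t}^{-1}(X)$,
$$\|\Ad(S_L(e^{it}))X-Y\|=\|\psi_{-t}(Y)-\Ad(\check S_L(e^{-it}))Y\|\to0.$$
The convergence is uniform, since $Y$ stays in a compact set. This proves \eqref{bf}. At $t=2\pi$, it shows that $\al^{(k)}_{2\pi}$ is independent of $k$, so this map fixes every $\B_m$.
\end{proof}

Convergence in \eqref{bf} improves itself to exponential convergence.

\begin{lemma}\label{fl}
For $Y\in\B_m$, let $Y_r=\Ad(R_{m+r-1}\dotsm R_m)Y\in\B_{m+r}$. Then, uniformly in $m\geq 1$, $t$ and $x$,
$$\|Y_{r+1}-Y_r\|\leq C\min\big(e^{-cr},(Cx)^{\lfloor r/2\rfloor}\big)\|Y\|.$$
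\end{lemma}

\begin{proof}
The map $Y\mapsto Y_r$ fixes $\B_{m-1}$, so it induces a contraction
$$\B_m/\B_{m-1}\to\B_{m+r}/\B_{m+r-1}.$$
Let $\ep(r)$ be the supremum of its norm over $m$. Then, $\ep(r+r')\leq\ep(r)\ep(r')$ and $\|Y_{r+1}-Y_r\|\leq2\ep(r)\|Y\|$.

Split off the last edge by writing $Y=\sum_{e,f}Y^{ef}\ot|e\rx\lx f|$, where $t(e)=t(f)$ and $\|Y^{ef}\|\leq\|Y\|$. Then, $Y_r=\sum_{e,f}Y^{ef}\ot\Ad(S_r)(|e\rx\lx f|)$. By \eqref{bf}, $\|Y_r-Y_{r-1}\|=o(1)\|Y\|$, uniformly in $m$, $t$ and $x$. Hence, $\ep(r)\leq1/2$ for some fixed $r$, which gives the first bound.

At $x=0$, $Y_1$ does not change $e_{m+1}$, so it commutes with the diagonal operator $R_{m+1}$. Thus, $\ep(2)=O(x)$, which gives the second bound.
\end{proof}

We have not used (A3), and the other assumptions are invariant under reversal of paths. So the mirror image of Lemma \ref{fl} also holds.

\section{The winding number}\label{ws}

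\subsection{Almost unitarity}

We write $\approx$ for equality up to $O(e^{-cN})$ in norm. Localized elements act on $\CC_N$ after truncation to radius $N/4$. For $|\ze|=1$, define
$$u(\ze)=\lim_{L\to\infty}\Ad(R_L\dotsm R_2)\big(\ze R_1'(\ze)R_1(\ze)^{-1}\big),\qquad\bar u=\int_0^{2\pi}u(e^{it})\,\frac{dt}{2\pi}.$$
These elements are self-adjoint, and $u(1)=h_1$. By Lemma \ref{fl}, they are localized, and regular in the sense of the Appendix.

\begin{proposition}\label{up}
Uniformly for $|\ze|=1$ and $0\leq x\leq x_1$,
$$T(\ze)T(\ze)^*\approx1,\qquad J(\ze):=\ze T'(\ze)T(\ze)^{-1}\approx\sum_{j\in\Z/N\Z}\si^j(u(\ze)).$$
\end{proposition}

\begin{proof}
We have $TT^*=\sum S_{ee}S_{ff}^*$, summed over $t(e)=t(f)$. Each term is the block of $\Ad(S_N)(|e\rx\lx f|)$ that takes the last edge from $f$ to $e$. By Lemma \ref{fl}, we may replace $S_N$ by $S_{N-1}$, which does not act on the last edge. The terms with $e\neq f$ then vanish. The others add up to $\Ad(S_{N-1})(\sum_e|e\rx\lx e|)=1$ on $\CC_N$.

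Applying $\ze\,d/d\ze$ to the factor $R_1$ of $S_N$ gives an operator $\approx uS_N$. After truncation, $u$ does not act on the last edge, so this term contributes $\approx uT$ to $\ze T'$. The other terms follow by cyclic symmetry.
\end{proof}

\subsection{Construction of the phases}

From now on, $N$ is large. The joint eigenvalues $t(\ze)$ of $T(\ze)$ have no zeros on the unit circle. The operator
$$Q=Q(x)=\int_0^{2\pi}J(e^{it})\,\frac{dt}{2\pi}\approx\sum_j\si^j(\bar u)$$
acts on a joint eigenvector as the winding number of $t$. Thus, $Q$ is self-adjoint with integer spectrum, and $Q(0)=\sum_jH(e_j,e_{j+1})$.

The second derivative in $x$ of $Q-\sum_j\si^j(\bar u)$ is bounded by a power of $N$, since the $R_j$ are unitary and $T^{-1}$ is bounded. By interpolation, $\partial_xQ\approx\sum_j\si^j(\partial_x\bar u)$.

Differentiating $e^{2\pi iQ}=1$ shows that $\Ad(e^{isQ})\partial_xQ$ has mean zero over $[0,2\pi]$. Integration by parts then gives $\partial_xQ=i[Q,A]$, where
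$$A=\int_0^{2\pi}s\,\Ad(e^{isQ})(\partial_xQ)\,\frac{ds}{2\pi}.$$
Let $U$ solve $\partial_xU=-iAU$, $U(0)=1$. It is unitary, commutes with the shift, and
\begin{equation}\label{qu}
Q(x)=UQ(0)U^*.
\end{equation}
In particular, all winding numbers are non-negative, and the vectors $\Psi_\ga=U|\ga\rx$, $\ga\in\Gamma$, form an orthonormal basis for $\ker Q$.

Let $\chi_s$ be the evolution of $\A$ generated by $\sum_j\si^j(\bar u)$. By the Appendix,
$$A\approx\sum_j\si^j(g),\qquad g=\int_0^{2\pi}s\,\chi_s(\partial_x\bar u)\,\frac{ds}{2\pi},$$
and $g$ is regular. Let $\beta$ be the automorphism generated by $\sum_j\si^j(g)$, with $x$ as time. Then, $U^*XU\approx\beta(X)$ for localized $X$. We define
$$\om_\ga(X)=\lx\ga|\beta(X)|\ga\rx.$$
Distinct ground states differ within each period, so
\begin{equation}\label{po}
\lx\Psi_{\ga_1},X\Psi_{\ga_2}\rx\approx\delta_{\ga_1\ga_2}\,\om_{\ga_1}(X).
\end{equation}
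The states $\lx\ga|\cdot|\ga\rx$ are pure, inequivalent product states. By the Appendix, the $\om_\ga$ therefore have the properties listed before part (a) of Theorem \ref{tt}. Correlations in $\Psi_\ga$ also decay exponentially, uniformly in $N$.

\subsection{The half-line}

Splitting off the first edge, we may view an element of $\B$ as a matrix $(X_{ef})$ with entries in $\B$.

\begin{proposition}\label{hp}
There are an irreducible representation $\pi_\ga$ of $\B$ on $\HH_\ga$ and a density matrix $\rho_\ga$, commuting with $a_0$, such that $\om_\ga(X)=\Tr(\rho_\ga\pi_\ga(X))$ on $\A_+$, and with the following properties.

\emph{(a)} $\pi_\ga(X)$ is continuous in $x$ in operator norm, and $\rho_\ga$ in trace norm. At $x=0$, $\pi_\ga$ is the natural action on paths and $\rho_\ga=|\ga\rx\lx\ga|$. Functions of $a_0$ act naturally for all $x$.

\emph{(b)} For each $k$, there is a projection $\Pi$ onto finitely many paths such that $\Tr((1-\Pi)\rho_\ga)=O(x^k)$ as $x\to0$.

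\emph{(c)} There is a unitary $v\mapsto\sum_ee\ot\Phi_ev$ from $\HH_\ga$ onto $\bigoplus_ee\ot1_{a_0=t(e)}\HH_{\ga'}$ that takes $\pi_\ga(X)$ to the matrix $(\pi_{\ga'}(X_{ef}))$.
\end{proposition}

\begin{proof}
Remove from the generator of $\beta$ the terms that involve both $e_0$ and $e_1$. Their norms are summable. By Lemma \ref{rl}, $\beta(X)=V^*\beta_+(X)V$ on $\A_+$, where $V$ is a regular unitary and $\beta_+$ is the automorphism of $\B$ generated by the terms in $\A_+$.

Let $\pi_\ga$ be $\beta_+$ followed by the natural action on $\HH_\ga$, which is irreducible. Let $\rho_\ga$ be the partial trace of the vector state $V|\ga\rx$ over the edges $e_j$, $j\leq0$. Then, (a) is clear. Part (b) holds since the Taylor coefficients of $V$ at $x=0$ are local.

If we also remove the terms involving $e_1$, then $\beta_+$ changes by an inner automorphism. The new automorphism acts as $\beta_+$ on each entry $X_{ef}$. This gives (c).
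\end{proof}

\section{Eigenvalues of the transfer matrix}\label{es}

\subsection{A priori bounds}

Fix $x>0$. Let $t$ be a joint eigenvalue of $T$ with winding number $w$. By Lemma \ref{el}, $|t|\leq C_0$ on $\An$, with $C_0\geq2$ independent of $N$.

\begin{lemma}\label{hl}
In a fixed neighbourhood of the unit circle, $t$ has no zeros and $|\ze t'/t|\leq C(w+1)$. For $x<|\ze|<1$, $|t(\ze)|\leq C_0e^{-c(\ze)w}$, where $c(\ze)>0$.
\end{lemma}

\begin{proof}
The function $t(\ze)\overline{t(1/\bar\ze)}-1$ is holomorphic and $O(e^{CN})$ near the unit circle, and it is $\approx0$ on the circle. By the three circles theorem, it is $\approx0$ for $|\log|\ze||\leq2\eta$, with $\eta>0$ fixed. So $t$ has no zeros there.

The function $F=\log(C_0/|t|)$ is non-negative and superharmonic on $\An$, and harmonic for $e^{-2\eta}<|\ze|<1$. Its mean on $|\ze|=e^{-\eta}$ is $\log C_0+\eta w+o(1)$. Harnack's inequality gives $cw\leq F\leq C(w+1)$ on that circle. The lower bound and the minimum principle give the second claim. The upper bound gives $|\log|t||\leq C(w+1)$ on $|\ze|=e^{-\eta}$, and by reflection on $|\ze|=e^\eta$. The gradient estimate for harmonic functions completes the proof.
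\end{proof}

\begin{lemma}\label{zl}
For $|\ze|=1$, $J(\ze)\Psi_\ga\approx0$. If $w=0$, then $t(\ze)\approx t(1)$ for $x<|\ze|\leq1$, and $t(1)^\varpi=1$.
\end{lemma}

\begin{proof}
The operator $J(\ze)$ preserves $\ker Q$. By \eqref{po}, its matrix in the basis $\Psi_\ga$ is $\approx$ diagonal, with entries $(N/\varpi)\sum_{j=1}^\varpi\om_\ga(\si^ju)$. By Lemma \ref{hl}, these are bounded in $N$. Hence,
\begin{equation}\label{zm}
\sum_{j=1}^\varpi\om_\ga(\si^ju(\ze))=0,
\end{equation}
and $J\Psi_\ga\approx0$. So $t\approx t(1)$ on the unit circle, and then inside by the three circles theorem. Finally, $T(1)^\varpi$ fixes each $\Psi_\ga$.
\end{proof}

\subsection{The gap}

To get a gap, we must remove the constant $C_0$ from Lemma \ref{hl}. We do so by showing that the powers of an eigenvalue are approximate eigenvalues for longer rows.

\begin{proposition}\label{gp}
For $x<|\ze|<1$, there is $c>0$ such that $|t(\ze)|\leq e^{-cw}$ for all $w\geq1$ and all large $N$.
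\end{proposition}

\begin{proof}
For large $w$, this follows from Lemma \ref{hl}. So fix $w\geq1$ and consider any sequence of eigenvalues $t_N$ with this winding number. By Lemma \ref{hl}, a subsequence converges in the open annulus and near the unit circle. The limit $t_\infty$ has winding number $w$ and is thus non-constant. By the maximum principle, it suffices to show that $|t_\infty|\leq1$ in the annulus.

Let $Uv$ be a unit eigenvector for $t_N$, and let $\phi=\ze t_N'/t_N$ on the unit circle. Then, $Q(0)v=wv$, and $v$ is an eigenvector of the shift. Truncate $\beta(u(\ze))$ to radius $r=\lfloor N^{1/4}\rfloor$, and let $\widetilde J(\ze)$ be the sum of its translates. Then, $U^*JU-\widetilde J\to0$. Here and below, convergence is uniform for $|\ze|=1$.

Take an interval $I$ of length $\lfloor N^{1/2}\rfloor$, and let $\Pi_\ga$ project onto the paths that agree with $\ga$ on $I$. By shift invariance and \eqref{gs},
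$$\Big\|v-\sum_\ga\Pi_\ga v\Big\|^2\leq\frac{w(|I|+2r_0)}N\to0.$$
The $\Pi_\ga$ preserve $\ker(Q(0)-w)$, on which $U^*JU$ is bounded by Lemma \ref{hl}. Hence, $\sum_\ga(\widetilde J-\phi)\Pi_\ga v\to0$. The terms of this sum are orthogonal, since $r\ll|I|$. Choose $\ga$ with $\|\Pi_\ga v\|$ maximal, and normalize $\Pi_\ga v$ to a unit vector $v_1$. In the state $v_1$, $\widetilde J$ has mean $\phi+o(1)$ and variance $o(1)$.

Fix $k$. Cut $v_1$ open in the middle of $I$ and join $k$ copies to a unit vector $v_k\in\CC_{kN}$. We claim that the mean and variance of $\widetilde J$, with the same radius $r$, are multiplied by $k$. For the mean, this is clear. The variance is a sum of covariances of pairs of translates. As the edges in $I$ are frozen, a pair contributes only if the supports overlap or if both meet the same copy of the complement of $I$. Each such pair for $v_1$ gives $k$ such pairs for $v_k$, with the same covariance. This proves the claim.

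It follows that $(U^*JU-k\phi)v_k\to0$ on $\CC_{kN}$. Integrate the squared norm over the circle and expand $Uv_k$ in joint eigenvectors. We find an eigenvalue $\tilde t$ on $\CC_{kN}$ such that $\ze\tilde t'/\tilde t-k\phi\to0$ in $L^2$. Then,
$$\tilde t(\ze)/\tilde t(1)-\big(t_N(\ze)/t_N(1)\big)^k\to0$$
on the unit circle. As both terms are bounded on $\An$, the same holds in the open annulus. Thus, $|t_\infty|^k\leq C_0$ for every $k$.
\end{proof}

\subsection{Proof of Theorem \ref{tt}}

Part (a) follows from Lemma \ref{zl} and Proposition \ref{gp}. By \eqref{gs}, the number of paths of a given length with $H\equiv0$ is bounded. By \eqref{qu}, there are therefore at most $(CN)^w$ eigenvalues with winding number $w\geq1$. Their contribution to the trace norm of $T^M$ is at most
$$\sum_{w\geq1}(CN)^we^{-cwM}\to0.$$
On $\ker Q$, we have $T^M\to1$, since $Me^{-cN}\to0$. Part (b) now follows from \eqref{po}. \qed

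\section{Corner transfer matrices}\label{cs}

\subsection{Invariance under the boost}

Fix $x>0$ and $\ga$, and write $\om=\om_\ga$.

\begin{proposition}\label{ip}
On $\A_+$, $\om\circ\al_t=\om$.
\end{proposition}

\begin{proof}
Consider the maps
\begin{gather*}
\delta X=i\sum_{j\in\Z}j[h_j,X],\qquad D_tX=i\sum_{j\in\Z}[\si^ju(e^{it}),X],\\
\tau_tX=\lim_{L\to\infty}\Ad\big(R_L(e^{it})\dotsm R_{-L}(e^{it})\big)X.
\end{gather*}
By Lemma \ref{fl} and its mirror image, $\tau_t$ is an automorphism of $\A$. Each of $\delta$, $D_t$, $\tau_t^{\pm1}$ and $\chi_s$ has norm at most $Cr^C$ on $\A_{[-r,r]}$, and takes unit elements to within $Cr^Ce^{-cr'}$ of $\A_{[-r-r',r+r']}$. So these maps preserve localized elements, and we may compose and differentiate them term by term. In particular, $\dot\tau_t=D_t\tau_t$. The generator of $\al$ is closed, so it equals $\delta$ on localized elements of $\A_+$.

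By Lemma \ref{zl}, $\om\circ D_t=0$, and thus $\om\circ\tau_t=\om$. Put $\varphi=\om\circ\delta$. Since $\delta\si=\si(\delta+D_0)$, we have $\varphi\circ\si^\varpi=\varphi$.

On elements supported in $[2,\infty)$, \eqref{bf} gives $\tau_t=\al_t\al^{(1)}_{-t}$. For such local $X$,
$$\om(\al_s\tau_tX)=\om(\tau_{s+t}\al^{(1)}_sX)=\om(\al_s^{(1)}X)$$
is independent of $t$. Differentiating at $s=0$ gives $\varphi(\tau_tX)=\varphi(X)$. By periodicity and summation, this holds for all localized $X$. Differentiating in $t$ gives $\varphi\circ D_t=0$. The mean of $D_t$ over $t$ generates $\chi_s$, so
$$\varphi(X)=\varphi(\bar X),\qquad\bar X=\int_0^{2\pi}\chi_s(X)\,\frac{ds}{2\pi}.$$

On $\CC_N$, $\bar X$ is $\approx$ the mean of $\Ad(e^{isQ})X$, which preserves $\ker Q$. By \eqref{po}, $\bar X\Psi_\ga\approx\om(X)\Psi_\ga$, and similarly for $\bar X^*$. Hence, $\om([h_j,\bar X])=0$ for all $j$, so $\varphi=0$. Finally, if $X\in\A_+$ is local, then $\al_tX$ is localized by \eqref{bf} and Lemma \ref{fl}. Thus, $\partial_t\,\om(\al_tX)=\varphi(\al_tX)=0$.
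\end{proof}

Since $\al_t$ fixes the functions of $a_0$, the state $\Tr(\rho_\ga\pi_\ga(\cdot))$ is invariant on all of $\B$. Its GNS representation is a multiple of $\pi_\ga$. So $\al_t$ extends to a $\si$-weakly continuous automorphism group of $B(\HH_\ga)$. Such a group has the form $\Ad(e^{itK})$, with $K=K_\ga$ self-adjoint \cite[Example 3.2.35]{br}. The operator $K$ commutes with $\rho_\ga$ and $a_0$. As $\al_{2\pi}$ is the identity, we may assume that its spectrum lies in $\Z$. We do not yet know that it is bounded below.

\subsection{Half transfer matrices}

We write $\HH=\HH_\ga$ and suppress $\pi_\ga$. By irreducibility, if $Y_L$ is a bounded sequence with $[Y_L,X]\to0$ for all $X\in\B$, then
\begin{equation}\label{ac}
Y_L-\Tr(\rho_\ga Y_L)\to0\quad\text{weakly}.
\end{equation}

Let $\ga^{(k)}$ be $\ga$ shifted $k$ times. Iterating Proposition \ref{hp}(c), we identify $\HH$ with the subspace of $\PP_k\ot\HH_{\ga^{(k)}}$ where the heights match. The commutant $\M_k$ of $\B_k$ is then the algebra of operators on $\HH_{\ga^{(k)}}$ that preserve the initial height. These algebras decrease, and $\bigcap_k\M_k=\mathbb C$.

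We write $\Tr_k$ for the trace on $\M_k$, and $\tr:\M_k\to\M_{k+1}$ for the partial trace $Y\mapsto\sum_eY_{ee}$ over the edge $e_{k+1}$. We let $K_k$, $\rho_k$ and $G_k$ denote the operators $K$, $\rho$ and $G$ of $\ga^{(k)}$, acting on $\HH$. Then, $e^{itK_k}$ implements $\al_t^{(k)}$, and $\tr\rho_k=\rho_{k+1}$. All these data repeat with period $\varpi$.

For $|\ze|=1$, define
$$W_k(\ze)=\ze^{-K_{k+1}}\ze^{K_k}\in\M_k.$$
If $K_kv=jv$ and $K_{k+1}v'=j'v'$, then
\begin{equation}\label{wm}
\lx v',W_k(\ze)v\rx=\ze^{j-j'}\lx v',v\rx.
\end{equation}

\begin{lemma}\label{wl}
Equation \eqref{wm} defines non-zero operators $W_k(\ze)\in\M_k$, bounded uniformly for $\ze\in\An$. Moreover,
\begin{equation}\label{rw}
R_{k+1}(\ze)W_{k+1}(\ze)=f_k(\ze)W_k(\ze),
\end{equation}
where $f_k$ is a scalar function, continuous on $\An$ and holomorphic inside.
\end{lemma}

\begin{proof}
We may take $k=0$. We first show that, in Hilbert--Schmidt norm,
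\begin{equation}\label{eq}
\big\|\partial_t\check S_L(e^{it})\rho_0^{1/2}\big\|_2\leq C.
\end{equation}
By Lemma \ref{fl}, $\partial_t\check S_L=i\check S_L\big(\sum_{0\leq j<L}u_j+O(1)\big)$, where $u_j=\si^ju(e^{-it})$. By \eqref{zm}, the sum has bounded mean in $\om$. Since $J\Psi_\ga\approx0$, we have $\sum_{j\in\Z}\cov(u_i,u_j)=0$ for each $i$. So its variance is
$$-\sum_{i\in[0,L)}\ \sum_{j\notin[0,L)}\cov(u_i,u_j),$$
which is bounded by the decay of correlations. This proves \eqref{eq}.

By \eqref{ps}, the unitaries $V_L(t)=e^{itK_1}\check S_L(e^{it})e^{-itK_0}$ asymptotically commute with $\B$. By \eqref{eq} and $[K_0,\rho_0]=0$, the functions $\Tr(\rho_0V_L(t))$ are equicontinuous. They equal $1$ at $t=0$. Along a subsequence, \eqref{ac} then shows that $V_L(t)$ converges weakly to a continuous scalar function that is not identically zero. Let its $m$-th Fourier coefficient be $b\neq0$, and put
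$$Y_L(\ze)=\frac{\ze^{-m}}b\int_0^{2\pi}e^{-imt}e^{itK_1}\check S_L(\ze e^{it})e^{-itK_0}\,\frac{dt}{2\pi}.$$
By Lemma \ref{el}, these operators are uniformly bounded on $\An$. For $v,v'$ as in \eqref{wm}, the integral picks out a single Laurent coefficient, so
$$\lx v',Y_L(\ze)v\rx=\ze^{j-j'}\lx v',Y_L(1)v\rx\to\ze^{j-j'}\lx v',v\rx.$$
This proves the first claim. It also shows that $W_0$ is weakly continuous on $\An$ and holomorphic inside.

On the unit circle, $R_1W_1$ and $W_0$ implement the same automorphism, by \eqref{ps}. So they are proportional. Taking a non-zero matrix element \eqref{wm} extends the ratio $f_0$ to $\An$, and \eqref{rw} follows by analytic continuation.
\end{proof}

We now use the second inversion relation. For $Y\in\M_{k+1}$ of trace class and $|\ze|=x$, define
$$F_k(Y)=W_k(\ze)^*\,G_kG_{k+1}^{-1}Y\,W_k(\ze)\in\M_k.$$
This map is positive, since $Y$ commutes with $G_k$ and $G_{k+1}$.

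\begin{lemma}\label{cl}
For $|\ze|=x$, the operator $c_k=\tr\big(G_kG_{k+1}^{-1}W_kW_k^*\big)$ is a positive scalar, independent of $\ze$. The maps $\hat F_k=F_k/c_k$ preserve the trace, and
$$\tr\circ\hat F_k=\hat F_{k+1}\circ\tr,\qquad|f_k(\ze)|^2=c_{k+1}/c_k.$$
\end{lemma}

\begin{proof}
For $Y\in\M_1$, we claim that
\begin{equation}\label{si}
\tr\big(R_1^*G_0G_1^{-1}YR_1\big)=G_1G_2^{-1}\tr(Y).
\end{equation}
The block of the left-hand side labelled by the edges $g:b\to\tilde c$ and $f:b\to c$ is
$$\sum_{b'}\sum_{f',g'}Y_{g'f'}\sum_{e:a\to b,\ e':a\to b'}\frac{G_a}{G_{b'}}\,\overline{R^{e'g'}_{eg}}\,R^{e'f'}_{ef}.$$
By (A3), the inner sum is $\delta_{fg}\delta_{f'g'}G_b/G_c$, which proves \eqref{si}.

Combining \eqref{rw} and \eqref{si} gives
$$|f_k|^2\,\tr\circ F_k=F_{k+1}\circ\tr.$$
As $\Tr_kF_k(Y)=\Tr_{k+1}(c_kY)$, it follows that $|f_k|^2c_k=c_{k+1}$. No $c_k$ is zero, since $W_k\neq0$. Hence, $c_k$ lies in $\M_j$ for all $j$, so it is a scalar. Rotating $\ze$ conjugates $c_k$ by $e^{itK_{k+1}}$ and thus does not change it. The other claims follow.
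\end{proof}

\subsection{Proof of Theorem \ref{ct}}

Put $\Delta_k=G_kx^{2K_k}$, which for the moment may be unbounded. For positive $Y$, we write $Y\leq\Delta_k$ if $\lx v,Yv\rx\leq\|\Delta_k^{1/2}v\|^2$ on the domain of $\Delta_k^{1/2}$. It is enough to check this for finite sums of eigenvectors of $K_k$.

Take $\ze=x$. If $v$ is such a sum for $K_0$, then \eqref{wm} gives $x^{K_1}W_0v=x^{K_0}v$. If $v'\in\HH_{\ga'}$ is such a sum for $K_1$, of fixed height, it gives $W_0^*(e\ot x^{K_1}v')=x^{K_0}(e\ot v')$. The definition of $c_0$ then becomes
\begin{equation}\label{td}
\sum_e\|\Delta_0^{1/2}(e\ot v')\|^2=c_0\|\Delta_1^{1/2}v'\|^2.
\end{equation}
The same holds for every $k$. Consequently,
\begin{equation}\label{two}
Y\leq\Delta_k\ \Rightarrow\ \tr Y\leq c_k\Delta_{k+1},\qquad
Y\leq\Delta_{k+1}\ \Rightarrow\ \hat F_k(Y)\leq c_k^{-1}\Delta_k.
\end{equation}

Identify $\M_\varpi$ with $\M_0$, and drop the index $0$. We obtain two positive trace-preserving maps
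$$\mathcal E=\tr^{\varpi},\qquad\mathcal F=\hat F_0\dotsm\hat F_{\varpi-1}$$
on the trace class operators in $\M$. They commute by Lemma \ref{cl}. The dual of $\mathcal E^m$ moves an operator into $\M_{m\varpi}$, and $\mathcal E(\rho)=\rho$. So \eqref{ac} gives
\begin{equation}\label{er}
\mathcal E^m(Y)\to\Tr(Y)\rho\quad\text{weakly}.
\end{equation}
Since $\mathcal F(\rho)$ is fixed by $\mathcal E$, we conclude that $\mathcal F(\rho)=\rho$.

Let $\bar c=c_0\dotsm c_{\varpi-1}$. We claim that $\bar c\leq1$. If $P$ is the spectral projection of $K$ for a bounded interval, then $P\rho\leq C_P\Delta$. Apply $\mathcal F^m$ to $\rho=P\rho+(1-P)\rho$. By \eqref{two}, for each eigenvector $v$ of $K$ of norm one,
$$\lx v,\rho v\rx\leq C_P\,\bar c^{\,-m}\lx v,\Delta v\rx+\Tr((1-P)\rho).$$
If $\bar c>1$, letting $m\to\infty$ and then $P\to1$ would give $\rho=0$.

Next, let $0\leq Y\leq\Delta$ have finite rank. As $\bar c\leq1$, \eqref{two} gives $\mathcal E^m(Y)\leq\Delta$. By \eqref{er}, $\Tr(Y)\rho\leq\Delta$. Taking the supremum over $Y$ shows that $Z_\ga=\Tr\Delta$ is finite and $Z_\ga\rho\leq\Delta$. Both sides have the same trace, so they are equal. This proves \eqref{cf}.

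It remains to find the spectrum. We now know that $K$ is bounded below with finite multiplicities, and we normalize its lowest eigenvalue to be $0$. Then,
$$x^{2K}=Z_\ga G^{-1}\rho,\qquad Z_\ga^{-1}=\|G^{-1}\rho\|.$$
By Proposition \ref{hp}(a), $Z_\ga$ and $x^{2K}$ are continuous for $x>0$. Let $P_{a,j}(x)$ be the projection onto $\{a_0=a,\ K=j\}$. It is continuous in norm, so its rank is constant for $0<x\leq x_1$.

As $x\to0$, $Z_\ga$ has a positive limit and $x^{2K}\to|\ga\rx\lx\ga|$. So there are unit vectors $v_x\in\ker K$ with $v_x\to|\ga\rx$. For $X\in\B$, Lemma \ref{bl} gives
$$e^{itK}\pi_\ga(X)v_x=\pi_\ga(\al_tX)v_x\to e^{itE}X|\ga\rx.$$
Thus, $e^{itK}\to e^{itE}$ strongly. Taking Fourier coefficients, $P_{a,j}(x)$ tends strongly to the projection $P_{a,j}(0)$ onto $\{a_0=a,\ E=j\}$.

Strong convergence could still lose rank. However, $P_{a,j}(x)\leq Cx^{-2j}\rho$. By Proposition \ref{hp}(b) with $k=2j+1$, we have $\Tr((1-\Pi)P_{a,j}(x))\to0$ whenever $\Pi$ projects onto a sufficiently large finite set of paths. Hence, the constant rank of $P_{a,j}(x)$ equals $\Tr(\Pi P_{a,j}(0))$ for all such $\Pi$. It is therefore the rank of $P_{a,j}(0)$. \qed

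\subsection{Proof of Theorem \ref{vt}}

Take $\Phi_e$ from Proposition \ref{hp}(c), so that $W_0(\ze)=\sum_ee\ot\Phi_e(\ze)$. Boundedness is part of Lemma \ref{wl}. The first two relations express unitarity, and the trace formula is \eqref{cf}. We will show that $f_k=c_k=1$.

Let $f=f_0\dotsm f_{\varpi-1}$. Iterating \eqref{rw} gives $\check S_{m\varpi}W_{m\varpi}=f^mW_0$. Apply this to $\rho^{1/2}$, with $\ze=e^{it}$. By periodicity and \eqref{eq},
$$|f(e^{it})^m-1|\leq C|t|+2\big\|(W_0(e^{it})-1)\rho^{1/2}\big\|_2.$$
For small $t$, the right-hand side is less than $1$. Since $m$ is arbitrary and $|f(e^{it})|=1$, we get $f=1$ on an arc, and thus on $\An$.

So no $f_k$ has zeros. Moreover, $|f_k|=1$ on the outer circle, $|f_k|$ is constant on the inner one by Lemma \ref{cl}, and $f_k(1)=1$. Hence, $f_k(\ze)=\ze^j$ for some integer $j$. By \eqref{td} and \eqref{cf}, $c_k=Z_k/Z_{k+1}$, where $Z_k=Z_{\ga^{(k)}}$. Therefore,
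$$x^{2j}=c_{k+1}/c_k=Z_{k+1}^2/Z_kZ_{k+2}.$$
The right-hand side is continuous in $x$ and has a positive limit at $x=0$. So $j$ is independent of $x$ and equals $0$. Thus, $f_k=1$. The $c_k$ are then equal and have product $1$, so $c_k=1$. This is the third relation of the theorem.

Finally, multiply the identity $W_0(\ze_1/\ze_2)=R_1(\ze_1/\ze_2)W_1(\ze_1/\ze_2)$ by $\ze_2^{-K_2}$ on the left and $\ze_2^{K_0}$ on the right. Since $K_2$ commutes with $R_1$, we obtain
$$W_1(\ze_2)W_0(\ze_1)=R_1(\ze_1/\ze_2)W_1(\ze_1)W_0(\ze_2),$$
whose components are the exchange relations. \qed

\section*{Appendix. Locality estimates.}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

Let $g\in\A$ be localized and self-adjoint, possibly depending continuously on time. Write $g=\sum_rg^r$, where $g^r\in\A_{[-r,r]}$ is self-adjoint of norm $O(e^{-cr})$. We call the elements $\si^j(g^r)$ the \emph{terms} of $\sum_j\si^j(g)$.

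We use the Lieb--Robinson bound in the following form; see \cite[\S3]{nsy}. Its proof needs only that disjointly supported operators commute, so it applies to path algebras. Any collection of terms generates an evolution by automorphisms of $\A$, and of $\B$ if the terms lie in $\A_+$. For bounded times and $X$ supported in an interval $I$, discarding the terms that do not lie within distance $r$ of $I$ changes the evolved operator by at most
\begin{equation}\label{al}
C|I|e^{-cr}\|X\|.
\end{equation}
The same bound holds on $\CC_N$, uniformly in $N$.

It follows that such evolutions preserve localized elements, and that the evolutions of a localized element in $\A$ and on $\CC_N$ differ by $O(e^{-cN})$. It also follows that they take product states to states with exponentially decaying correlations.

We call a family $X(x)\in\A$ \emph{regular} if there are a complex neighbourhood $\mathcal U$ of $[0,x_1]$ and holomorphic maps $X_r:\mathcal U\to\A_{[-r,r]}$ such that
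\begin{enumerate}
\item[(i)] $\|X-X_r\|\leq Ce^{-cr}$ on $[0,x_1]$;
\item[(ii)] $\|X_r\|\leq Ce^{Cr}$ on $\mathcal U$;
\item[(iii)] each Taylor coefficient of $X_r$ at $0$ is independent of $r$ for large $r$.
\end{enumerate}
Applying the two-constants theorem to $X_{r+1}-X_r$, we may shrink $\mathcal U$ to a convex set on which $X$ extends holomorphically and (i) holds. In particular, $\partial_xX$ is regular, and the Taylor coefficients of $X$ at $0$ are local. For regular $g$, we take the terms to be the translates of $g_r-g_{r-1}$, with $g_r$ self-adjoint for real $x$.

\begin{lemma}\label{rl}
Let $X$ and $g=g^*$ be regular.

\emph{(a)} $\chi_s(X)$ is regular, uniformly for bounded $s$.

\emph{(b)} If $\beta$ is generated by any collection of terms of $g$, with $x$ as time, then $\beta(X)$ is regular.

\emph{(c)} If $\beta'$ is obtained from $\beta$ by removing terms that all involve a given edge, then $\beta(X)=V^*\beta'(X)V$ for a regular unitary $V$, independent of $X$.
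\end{lemma}

\begin{proof}
In (a) and (b), approximate by evolving $X_{\lfloor r/2\rfloor}$ with the terms in $\A_{[-r,r]}$. Then, (i) follows from \eqref{al}. These terms have total norm $O(r)$ on $\mathcal U$, which gives (ii).

For (iii), note that only terms of bounded range contribute to a given order in $x$. In (b), each Taylor coefficient is thus a finite sum of iterated commutators of local operators. In (a), the generator at $x=0$ is $\sum_jH(e_j,e_{j+1})$, whose evolution enlarges supports by at most one edge on each side. The Dyson expansion around it gives the same conclusion.

In (c), the sum $Y$ of the removed terms is regular. The interaction picture gives the formula, with $\partial_xV=-i\beta'(Y)V$ and $V(0)=1$. By (b), $\beta'(Y)$ is regular. Solving the same equation with its approximants shows that $V$ is regular.
\end{proof}

\end{document}
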